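\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[On the law of the scattering states]{On the law of the scattering states\\ for the 1D nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing nonlinear Schr\"odinger equation on the line with a short range, mass subcritical power $3<p<5$, and the Gaussian measure associated with the harmonic oscillator. Burq and Thomann proved that typical solutions scatter, and that at each finite time their law is equivalent to the law of the free solution. We determine whether absolute continuity survives at infinite time. The wave operator is defined almost everywhere. It sends the Gaussian measure to an absolutely continuous measure if $p>7/2$, and to a singular measure if $p\le 7/2$. The law of the scattering states has a transition at the same exponent, and above the Strauss exponent the Gaussian measure is quasi-invariant under the scattering operator. No smallness of the data is assumed.
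\end{abstract}
\maketitle

\section{Introduction}
\subsection{The framework}
This article concerns the scattering theory of
\begin{equation}\label{NLS}
i\partial_s v+\partial_y^2v=f(v),\qquad f(v):=|v|^{p-1}v,\qquad (s,y)\in\R\times\R,
\end{equation}
where $3<p<5$ throughout. In this range, data of finite energy and variance scatter in $L^2$ (\cite{TY}). Their solutions decay like free waves when $p$ is larger than the Strauss exponent (\cite{Ts})
$$p_1:=\frac{3+\sqrt{17}}2\approx 3.56 .$$

Let $H=-\partial_x^2+x^2$, with its Hermite basis $e_n$ and eigenvalues $\lambda_n=2n+1$. We write $\HH^r$ for the space with norm $\|H^{r/2}u\|_{L^2}$. Let $\mu$ be the law on $\HH^{-1}$ of
\begin{equation}\label{series}
\varphi=\sum_{n\ge0}\frac{\gamma_n}{\sqrt{\lambda_n}}\,e_n ,
\end{equation}
where the $\gamma_n$ are independent standard complex Gaussians. A typical sample has the local regularity of a Brownian path. It belongs to $L^q$ for all $q>2$ and has infinite mass.

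Scattering for \eqref{NLS} with these data was proved by Burq, Thomann and Tzvetkov \cite{BTT} for odd $p\ge5$, and by Burq and Thomann \cite{BT} for all $p>3$. It is also shown in \cite{BT} that, for each $s\in\R$, the images of $\mu$ by the nonlinear flow and by the linear flow have the same null sets. For $p<5$ the bounds comparing these two measures degenerate as $|s|\to\infty$. This leaves open whether the nonlinear effects can be detected, with probability one, on the asymptotic states.

For finite times, the quasi-invariance of Gaussian measures under Hamiltonian PDEs has been much studied since \cite{Tz}, see for instance \cite{DT,ST,TV}. Examples of singular transport are given in \cite{CT,Coe}. Wave operators for randomized final states in $L^2$ were constructed in \cite{Mu,NY}. To our knowledge, the transport of Gaussian measures by wave operators had not been determined below the mass critical power.

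By a solution on an interval $I$ we mean a function in $L^{p-1}_{loc}(I;L^\infty)\cap L^p_{loc}(I;L^{2p})$ satisfying the Duhamel formula. Its nonlinearity is then in $L^1_{loc}(I;L^2)$. Gronwall's lemma in $L^2$ shows that a solution is determined by its value at one time.

\subsection{Results on the wave operator}
We work at $s=-\infty$. The case $s=+\infty$ follows by complex conjugation, which preserves $\mu$. Our main result is the following dichotomy.

\begin{theorem}\label{thwave}
Let $3<p<5$. For $\mu$-almost every $\varphi$ there is a unique solution of \eqref{NLS} on $(-\infty,0]$ such that $\|v(s)-e^{is\partial_y^2}\varphi\|_{L^2}\to0$ as $s\to-\infty$ and
\begin{equation}\label{regular}
\int_{-\infty}^0\|v(s)\|_{L^\infty}^{p-1}\,ds<\infty .
\end{equation}
Set $\Omega\varphi:=v(0)$.
\begin{enumerate}
\item If $p>7/2$, then $\Omega_*\mu$ is absolutely continuous with respect to $\mu$.
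\item If $p\le7/2$, then $\Omega_*\mu$ and $\mu$ are mutually singular.
\end{enumerate}
\end{theorem}

\subsection{Results on the scattering states}
We now prescribe $v(0)=\psi$. For $\mu$-almost every $\psi$ the solution is global and the limit
$$S\psi:=\lim_{s\to-\infty}e^{-is\partial_y^2}v(s)$$
exists in $\HH^{-1}$. These facts are known from \cite{BT} and are recovered in Section \ref{sectqi}. We denote by $S_+\psi$ the limit at $+\infty$, and by $\mathcal R$ the set of data $\psi$ for which \eqref{regular} holds. We also set
$$p_0:=\frac{7+\sqrt{41}}4\approx3.35 .$$

\begin{theorem}\label{thscat}
Let $3<p<5$.
\begin{enumerate}
\item If $p>7/2$, then $S_*(1_{\mathcal R}\,\mu)$ is equivalent to $\mu$. In particular $\mu\ll S_*\mu$.
\item If $p>p_1$, then $\mu(\mathcal R)=1$. The measures $S_*\mu$ and $\Omega_*\mu$ are equivalent to $\mu$, and so is the image of $\mu$ by the scattering operator $S_+\circ\Omega$.
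\item If $p\le7/2$, then $S_*(1_{\mathcal R}\,\mu)\perp\mu$. If $p_0<p\le7/2$, then $S_*\mu\perp\mu$.
\end{enumerate}
\end{theorem}

Thus, for $p>p_0$, the law of the scattering state is singular exactly when $p\le 7/2$. We do not prove that $\mu(\mathcal R)=1$ for $p\le p_1$. Because of this, we do not exclude an additional singular part of $S_*\mu$ when $7/2<p\le p_1$, nor an absolutely continuous part when $3<p\le p_0$. Theorem \ref{thwave} has no such restriction.

The exponent $7/2$ can be guessed as follows. The lens transform sends $s=-\infty$ to $t=0$ and puts a coefficient of size $t^{-a}$, with $a=(5-p)/2$, in front of the nonlinearity. The linearized equation couples a frequency $k$ to the conjugate of the frequency $-k$. The singularity at $t=0$ therefore creates a correlation between these two frequencies, of relative size
$$\Big|\int_0^1t^{-a}e^{2ik^2t}\,dt\Big|\simeq|k|^{-(p-3)} .$$
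This is square summable if and only if $p>7/2$.

The proof does not follow individual frequencies. The logarithm of the Radon--Nikodym derivative is the integral of the singular coefficient against the time derivative of the potential energy, so it is enough to expand this one scalar function near $t=0$. Along a free Gaussian wave it has H\"older regularity $3/4$ in mean square. The first nonlinear correction has size $t^{3/2-a}$, and a law of large numbers shows that it has a sign. Both contributions to the density are bounded when $a<3/4$. When $a\ge3/4$ the second one diverges and dominates the first.

Section \ref{sectprel} introduces the lens transform and the function spaces. In Section \ref{sectqi} we compute the densities away from the singular time. The wave operator is constructed in Section \ref{sectwave}, and Section \ref{sectgauss} contains the two main probabilistic estimates. Theorems \ref{thwave} and \ref{thscat} are proved in Sections \ref{sectpf1} and \ref{sectpf2}.

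\section{Preliminaries}\label{sectprel}
We write $\|\cdot\|_q$ for the $L^q(\R)$ norm, $\langle u,w\rangle=\int u\bar w$, and $U(t)=e^{-itH}$. The group $U(t)$ preserves $\mu$. We fix $\sigma\in(\frac13,\frac12)$ close enough to $\frac12$, depending on $p$. The letter $\eps$ denotes positive numbers that can be made arbitrarily small by this choice. In the purely Gaussian estimates, $\eps>0$ is arbitrary.

\subsection{The lens transform}
Let $t_*=\pi/4$. For $t\in(0,t_*]$ and $\theta=t-t_*$ we set, as in \cite{BTT,BT},
$$u(t,x)=\frac{e^{-\frac i2x^2\tan2\theta}}{\sqrt{\cos2\theta}}\;v\Big(\frac{\tan2\theta}2,\frac x{\cos2\theta}\Big).$$
This transformation preserves the $L^2$ norm and sends $e^{is\partial_y^2}\varphi$ to $U(t-t_*)\varphi$. It turns \eqref{NLS} on $(-\infty,0]$ into the case $\beta=1$ of
\begin{equation}\label{lens}
i\partial_tu=Hu+\beta g(t)f(u),\qquad g(t):=(\sin2t)^{-a},\qquad a:=\frac{5-p}2\in(0,1).
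\end{equation}
The value $\beta=2$ will be used once, in Section \ref{sectpf2}. Unless stated otherwise, $\beta=1$. The function $g$ decreases on $(0,t_*]$ to $g(t_*)=1$, and $p>7/2$ means $a<3/4$.

We have $u(t_*)=v(0)$, and \eqref{regular} becomes $\int_0^{t_*}g\|u\|_\infty^{p-1}dt<\infty$. Since $U(t_*)$ preserves $\mu$, we may from now on call $\lim_{t\to0}U(-t)u(t)$ the scattering state.

We introduce the potential energy and a linear functional of functions of time,
$$P(u):=\frac2{p+1}\int|u|^{p+1},\qquad \Theta_{r,t}[F]:=g(r)F(r)-g(t)F(t)+\int_r^tg'F .$$
For absolutely continuous $F$ we have $\Theta_{r,t}[F]=-\int_r^tgF'$. Since $p>3$, the map $f$ is $C^3$. Its real differential is $f'(u)h=V(u)h+W(u)\bar h$, where
$$V(u)=\tfrac{p+1}2|u|^{p-1},\qquad W(u)=\tfrac{p-1}2|u|^{p-3}u^2 .$$

\subsection{Function spaces}
For $\zeta=(y,\eta)\in\R^2$ let $\T_\zeta u(x)=e^{i\eta(x-y/2)}u(x-y)$. These isometries of $L^q$ commute with $f$. They satisfy $U(t)\T_\zeta=\T_{\zeta(t)}U(t)$, where $\zeta(t)$ is a rotation of $\zeta$. We use two forms of Mehler's formula (see \cite{Fo}):
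\begin{equation}\label{mehler}
e^{-rH}(x,x)=\frac{e^{-x^2\tanh r}}{\sqrt{2\pi\sinh2r}},\qquad
e^{-rH}=\frac1{4\pi\sinh r}\int_{\R^2}e^{-\frac{|\zeta|^2}{4\tanh r}}\,\T_\zeta\,d\zeta .
\end{equation}
Let $\Pi_{\le N}$ be the spectral projector on $\lambda_n\le N^2$, and $\Pi_{>N}=1-\Pi_{\le N}$. For dyadic $N\ge1$ let $\Pi_N$ be the projector on $N^2\le\lambda_n<4N^2$.

If $L$ is a product of $j\ge0$ factors equal to $x$ or $\partial_x$, then $Le_n$ is a combination of $e_{n-j},\dots,e_{n+j}$ with coefficients $O(\lambda_n^{j/2})$. Hence \eqref{mehler} with $r=N^{-2}$ gives
\begin{equation}\label{spectral}
\sum_{\lambda_n\le4N^2}|Le_n(x)|^2\lesssim N^{2j+1}e^{-cx^2/N^2}.
\end{equation}
In particular $\|\Pi_Nw\|_\infty\lesssim N^{1/2}\|\Pi_Nw\|_2$. For $0<\alpha<1$ we define
$$\|w\|_{X^\alpha_q}:=\|w\|_q+\sup_{\zeta\ne0}|\zeta|^{-\alpha}\|\T_\zeta w-w\|_q,\qquad X:=X_2^\sigma .$$
The group $U(t)$ is isometric on $X_2^\alpha$. The weight in the second formula of \eqref{mehler} has mass $1/\cosh r$, so
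\begin{equation}\label{heat}
\|(1-e^{-H/N^2})w\|_q\lesssim N^{-\alpha}\|w\|_{X_q^\alpha},\qquad\|\Pi_Nw\|_2\lesssim N^{-\alpha}\|w\|_{X_2^\alpha}.
\end{equation}
Set $D_\tau=U(\tau)-1$. Summing over $N$ we get
\begin{equation}\label{Dw}
\|D_\tau w\|_2\lesssim|\tau|^{\alpha/2}\|w\|_{X_2^\alpha},\qquad|\langle D_\tau w,G\rangle|\lesssim|\tau|^\alpha\|w\|_{X_2^\alpha}\|G\|_{X_2^\alpha}.
\end{equation}
Let $Q=(1-2\sigma)^{-1}$, which is large. We recall the Strichartz estimate $\|U(t)w\|_{L^4((-1,1);L^\infty)}\lesssim\|w\|_2$. Interpolating with the bound for $\|\Pi_Nw\|_\infty$ and summing over $N$, we obtain
\begin{equation}\label{embed}
\|w\|_q+\|U(t)w\|_{L^Q((-1,1);L^\infty)}\lesssim\|w\|_X,\qquad2\le q\le Q .
\end{equation}

\subsection{Bounds on Gaussian free waves}
Summing \eqref{spectral} over dyadic blocks we get, for $j\ge1$,
\begin{equation}\label{variance}
\E|\varphi(x)|^2\lesssim\langle x\rangle^{-1},\quad\E|\Pi_{>N}\varphi(x)|^2\lesssim N^{-1},\quad\E|L\Pi_{\le N}\varphi(x)|^2\lesssim N^{2j-1}e^{-cx^2/N^2}.
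\end{equation}
Thus $\Pi_{\le N}\varphi\to\varphi$ in $L^m(\mu;L^q)$ for $2<q<\infty$ and $m<\infty$. For any multiplier with $|b|\le1$, any $j\geq 0$ and any $m<\infty$, we also have
\begin{equation}\label{gausssup}
\Big\|\sup_t\|L\,b(H)U(t)\Pi_N\varphi\|_\infty\Big\|_{L^m(\mu)}\lesssim N^{j-\frac12+\eps}.
\end{equation}
At a fixed time this follows from \eqref{spectral} and $\|F\|_\infty^{q+2}\lesssim\|F\|_q^q\|F'\|_2^2$, with $q$ large. Taking $m$ large handles a grid of $N^3$ times in one period. Between the grid points we bound the time derivative by $N^{j+5/2}\|\Pi_N\varphi\|_2$.

Let $A_N=(1-e^{-H/N^2})^{-1}$, which is bounded on the range of $\Pi_N$. We define
$$Z(\varphi):=\sup_NN^\sigma\Big(N^{-\frac12}\|\Pi_N\varphi\|_2+\sup_t\sum_A\|AU(t)\Pi_N\varphi\|_\infty\Big),$$
where $A$ runs over $1$, $N^{-1}x$, $N^{-1}\partial_x$, $N^{-2}H$, $A_N$ and $N^{-2}HA_N$. This quantity is invariant under $U(t)$. It is finite $\mu$-almost everywhere by \eqref{gausssup}.

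\begin{lemma}\label{lemZ}
If $Z(z)\le K$, then
$$\|z\|_3+\|z\|_{X_\infty^\sigma}\lesssim K,\qquad\|D_\tau z\|_\infty\lesssim K|\tau|^{\sigma/2},\qquad|\langle D_\tau z,G\rangle|\lesssim K|\tau|^\sigma\|G\|_{X_1^\sigma}.$$
\end{lemma}
\begin{proof}
We sum over $N$ the bounds $\|\Pi_Nz\|_3\lesssim KN^{1/3-\sigma}$ and
$$\|(\T_\zeta-1)\Pi_Nz\|_\infty\lesssim KN^{-\sigma}\min(1,N|\zeta|),\qquad\|D_\tau\Pi_Nz\|_\infty\lesssim KN^{-\sigma}\min(1,N^2|\tau|).$$
The last one also holds for $A_N\Pi_Nz$. For the pairing we write $\langle D_\tau\Pi_Nz,G\rangle=\langle D_\tau A_N\Pi_Nz,(1-e^{-H/N^2})G\rangle$ and use \eqref{heat}.
\end{proof}

\section{Quasi-invariance away from the singular time}\label{sectqi}
The results of this section are essentially those of \cite{BT}, from which we take inequality \eqref{BTineq}. We give the proof since we need the exact density, in the form used in \cite{DT}.

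\begin{prop}\label{propqi}
Let $\beta\in\{1,2\}$ and $r\in(0,t_*]$. For $\mu$-almost every $\psi$, equation \eqref{lens} has a solution on $(0,t_*]$ with $u(r)=\psi$. For every $t\in(0,t_*]$ and every Borel function $h\ge0$,
\begin{equation}\label{density}
\int h(u(t))\,e^{-\beta\Theta_{r,t}[P(u)]}\,d\mu(\psi)=\int h\,d\mu .
\end{equation}
In particular the law of $u(t)$ is equivalent to $\mu$. If $\beta=1$ and $r=t_*$, then almost surely
\begin{equation}\label{apriori}
P(u(t))+g(t)^{-\frac1{p+3}-\eps}\|u(t)\|_\infty\in L^m(0,t_*)\qquad\text{for all }m<\infty .
\end{equation}
\end{prop}

\begin{proof}
We first take $r=t_*$. Write $\Pi=\Pi_{\le N}$ and let $u_N(t)=\Phi_t\psi$ solve
$$i\partial_tu_N=Hu_N+\beta g\,\Pi f(\Pi u_N),\qquad u_N(t_*)=\psi .$$
Set $d\nu_t=e^{-\beta g(t)P(\Pi u)}d\mu(u)$. The energy $\|\Pi u_N\|_{\HH^1}^2+\beta gP(\Pi u_N)$ has derivative $\beta g'P(\Pi u_N)$, and the high modes evolve linearly. Liouville's theorem gives
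\begin{equation}\label{liouville}
\int h(u_N(t))\exp\Big(\beta\int_t^{t_*}g'P(\Pi u_N)\Big)d\nu_{t_*}=\int h\,d\nu_t .
\end{equation}
For a Borel set $A$ let $y(t)=\nu_t(\Phi_tA)$. By \eqref{liouville} and Jensen's inequality,
$$y'=\frac{|g'|}g\int_{\Phi_tA}\beta gP(\Pi u)\,d\nu_t\le\frac{|g'|}g\,y\log\frac1y .$$
Hence $g^{-1}\log(1/y)$ is nondecreasing, and for every Borel set $E$
\begin{equation}\label{BTineq}
\nu_{t_*}\big(u_N(t)\in E\big)\le\nu_t(E)^{1/g(t)}\le\mu(E)^{1/g(t)}.
\end{equation}

Fix $I=[\delta,t_*]$ with $\delta>0$. By \eqref{BTineq}, for $3\le q\le\infty$ all moments of $\|\Pi u_N(t)\|_q$ under $\nu_{t_*}$ are bounded, uniformly in $N$ and $t\in I$. We have $\|(1-\Pi)f(\Pi\varphi)\|_2\to0$ in every $L^m(\mu)$. So \eqref{BTineq} also shows that the mean of $\|(1-\Pi)f(\Pi u_N(t))\|_2$ tends to zero, uniformly on $I$. Set
$$a_N:=1+\int_I\big(\|\Pi u_N\|_\infty^{p-1}+\|\Pi u_N\|_{2p}^p\big)dt,\qquad b_N:=\int_I\|(1-\Pi)f(\Pi u_N)\|_2\,dt .$$
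Since $P(\Pi\psi)$ is bounded in $\mu$-probability, so is $a_N$, and $b_N\to0$ in $\mu$-probability.

Let $z=U(t-t_*)\psi$ and $w_N=u_N-z$, so that $\Pi u_N=w_N+\Pi z$. For $N<N'$, Gronwall's lemma gives
$$\sup_I\|w_N-w_{N'}\|_2\le Ce^{C(a_N+a_{N'})}\Big(b_N+\|(\Pi_{\le N'}-\Pi_{\le N})z\|_{L^p(I;L^{2p})}\Big).$$
Thus $w_N$ converges in probability in $C(I;L^2)$ to some $w$. By Fatou's lemma, $u=z+w$ inherits the moment bounds. The same Lipschitz estimate shows that $f(\Pi u_N)\to f(u)$ in $L^1(I;L^2)$ in probability, so $u$ is a solution.

Interpolating with the bounds in $L^\infty$, we see that $P(\Pi u_N)\to P(u)$ in probability, at each fixed time and in $L^1(I)$. The weights in \eqref{liouville} are at most one, so we can pass to the limit for $h$ bounded and continuous on $\HH^{-1}$. The limit is an identity between finite measures and extends to all Borel $h\ge0$. Replacing $h$ by $he^{\beta g(t)P}$ gives \eqref{density}.

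The map $\psi\mapsto u(r)$ is injective, and we have just seen that it sends $\mu$ to an equivalent measure. It is therefore invertible modulo null sets. The case of a general $r$ follows by composition, since $\Theta_{r,t}=\Theta_{r,t_*}+\Theta_{t_*,t}$.

Finally let $\beta=1$. By \eqref{BTineq} and Fernique's theorem, uniformly in $N$ and $t$,
$$\nu_{t_*}\big(P(\Pi u_N(t))>R\big)\le e^{-R},\qquad\nu_{t_*}\big(\|\Pi u_N(t)\|_{C^\sigma}>R\sqrt{g(t)}\big)\le Ce^{-cR^2}.$$
We combine this with $\|u\|_\infty^{p+1+1/\sigma}\lesssim P(u)\|u\|_{C^\sigma}^{1/\sigma}$ and Fatou's lemma. All moments of the function in \eqref{apriori} under $e^{-P}\mu$ are then bounded uniformly in $t$. Fubini's theorem concludes.
\end{proof}

We have $\|f(u)\|_{\HH^{-1}}\lesssim\|u\|_{p+1}^p$ and $a<1$. So \eqref{apriori} implies that $U(-t)u(t)$ converges in $\HH^{-1}$ as $t\to0$. This defines $S\psi$ almost everywhere.

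\section{Construction of the wave operator}\label{sectwave}
The arguments of this section are deterministic.

\subsection{Existence}
\begin{prop}\label{proplocal}
For every $K\ge1$ there is $t_K\in(0,\pi/8)$ with the following property. Let $\beta\in\{1,2\}$, $0\le\delta<t_K$ and $Z(\varphi)+\|\omega\|_X\le K$. Then the equation
\begin{equation}\label{duhamel}
u(t)=U(t)(\varphi+\omega)+w(t),\qquad w(t)=-i\beta\int_\delta^tg(s)U(t-s)f(u(s))\,ds,
\end{equation}
has a solution on $[\delta,t_K]$ such that $\|u\|_{L^QL^\infty}\lesssim_K1$ and
\begin{equation}\label{wbound}
\|w(t)\|_X+\int_\delta^tg\big(\|f(u)\|_X+\|u\|_\infty^{p-1}\big)ds\lesssim_Kt^{1-a-\eps}.
\end{equation}
As $\delta\to0$, $w(t_K)$ converges in $L^2$ to its value for $\delta=0$.
\end{prop}
\begin{proof}
Let $Z(z)\le K$. Since $f$ commutes with $\T_\zeta$, Lemma \ref{lemZ} gives
\begin{equation}\label{product}
\begin{aligned}
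\|f(z+w)\|_2&\lesssim_K1+\|w\|_\infty^{p-1}\|w\|_2,\\
\|(\T_\zeta-1)f(z+w)\|_2&\lesssim_K(1+\|w\|_\infty)^{p-1}\big(\|(\T_\zeta-1)w\|_2+|\zeta|^\sigma(1+\|w\|_2)\big).
\end{aligned}
\end{equation}
Consider the unit ball of $L^\infty X\cap L^QL^\infty$, which is complete for the distance of $L^\infty L^2$. For $w$ in this ball we apply \eqref{product} to $U(t)\omega+w$. By \eqref{embed} and H\"older's inequality in time, the integral in \eqref{wbound} is at most $C_Kt^{1-a-(p-1)/Q}$.

By \eqref{embed} and Minkowski's inequality, the Duhamel map preserves the ball when $t_K$ is small. It is a contraction because $\int g\|u\|_\infty^{p-1}$ is small. The same Lipschitz estimate bounds the $L^2$ distance between the solutions with parameters $\delta$ and $0$ by $C_K\delta^{1-a-\eps}$.
\end{proof}

For $Z(\varphi)\le K$ we denote by $u_\varphi$ the solution with $\beta=1$, $\delta=0$, $\omega=0$. Gronwall's lemma shows that it is unique in the class of Theorem \ref{thwave}.

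We extend it to $[t_K,t_*]$, where $g$ is bounded, by a splitting of the data as in \cite{VV}. Write $u=z_N+r$ with $z_N=\sum_{M\ge N}\Pi_MU(t)\varphi$. Then
$$\|z_N\|_3\lesssim_K1,\qquad\|z_N\|_\infty\lesssim_KN^{-\sigma},\qquad\|r(t_K)\|_2\le R:=C_KN^{\frac12-\sigma}.$$
As long as $\|r\|_2\le2R$, the equation for $r$ is solved by contraction in $L^\infty L^2\cap L^4L^\infty$ on intervals of length $\gtrsim_K R^{-C}$. Here we use $p<5$, and $C$ depends only on $p$. Moreover
$$\Big|\frac d{dt}\|r\|_2^2\Big|=2g\Big|\int|u|^{p-1}\im(z_N\bar r)\Big|\lesssim_KN^{-\sigma}\big(\|r\|_2+\|r\|_\infty^{p-2}\|r\|_2^2\big).$$
The total variation of $\|r\|_2^2$ is thus $O_K(N^{-\sigma}R^{C})$. This is less than one for large $N$, because $\sigma$ is close to $\frac12$. So $u_\varphi$ exists on $(0,t_*]$, and $\Omega\varphi=u_\varphi(t_*)$ is defined whenever $Z(\varphi)<\infty$. Being built from limits of Picard iterates, $\Omega$ is measurable.

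\subsection{The variation of the potential energy}
For $0<\tau<1$ we define
$$\B_\tau(u):=\im\big\langle f(U(\tau)u),\,U(\tau)f(u)\big\rangle .$$
Let $u$ be given by Proposition \ref{proplocal}. The path $s\mapsto U(t-s)u(s)$ is absolutely continuous in $L^{p+1}$, with derivative $-i\beta g(s)U(t-s)f(u(s))$. Differentiating $P$ along it we find
\begin{equation}\label{expansion}
P(u(t))=P\big(U(t)(\varphi+\omega)\big)-2\beta\int_\delta^tg(s)\,\B_{t-s}(u(s))\,ds .
\end{equation}

The functional $\B_\tau$ contains a cancellation. Set $G(u)=|u|^{2p-2}u$ and $R(u,d)=f(u+d)-f(u)-f'(u)d$. We have $\im\langle f'(u)d,f(u)\rangle=\im\langle d,G(u)\rangle$, hence
\begin{equation}\label{four}
\begin{aligned}
\B_\tau(u)={}&\im\langle f(u),D_\tau f(u)\rangle+\im\langle f(U(\tau)u)-f(u),D_\tau f(u)\rangle\\
&+\im\langle D_\tau u,G(u)\rangle+\im\langle R(u,D_\tau u),f(u)\rangle .
\end{aligned}
\end{equation}

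\begin{lemma}\label{lemB}
If $Z(z)+\|w\|_X\le K$, then
$$|\B_\tau(z)|\lesssim_K\tau^{\frac12-\eps},\qquad|\B_\tau(z+w)-\B_\tau(z)|\lesssim_K\tau^{\frac12-\eps}\|w\|_X .$$
\end{lemma}
\begin{proof}
Let $(\tilde z,\tilde w)$ be the image of $(z,w)$ by $\T_\zeta$, with $|\zeta|\le1$, or by $U(\tau)$. Put $\rho=|\zeta|$ in the first case and $\rho=\sqrt\tau$ in the second. The function $M=|z|+|\tilde z|+|w|+|\tilde w|$ is bounded in $L^3\cap L^Q$, and
$$\|\tilde z-z\|_\infty\lesssim_K\rho^\sigma,\qquad\|\tilde w-w\|_2\lesssim\rho^\sigma\|w\|_X,\qquad\|\tilde w-w\|_Q\lesssim\|w\|_X .$$
Since $Q$ is large, interpolation and H\"older's inequality give
$$\|M^b(\tilde w-w)\|_2\lesssim_K\rho^{\frac12-\eps}\|w\|_X,\qquad0\le b\le2p .$$
Let $A$ be $f$ or $G$, and let $d$ be its degree. Pointwise, $|A(\tilde z)-A(z)|\lesssim M^{d-1}|\tilde z-z|$ and
$$\big|A(\tilde z+\tilde w)-A(z+w)-A(\tilde z)+A(z)\big|\lesssim M^{d-1}|\tilde w-w|+M^{d-2}|w||\tilde z-z| .$$

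We first use these inequalities with $\T_\zeta$. For some $\alpha=\frac12-\eps$, they show that $f(z)$ is bounded in $X_2^\alpha$ and that $G(z)$ is bounded in $X_1^\alpha\cap X_2^\alpha$. They also show that replacing $z$ by $z+w$ changes these functions by $O_K(\|w\|_X)$ in the same norms. With \eqref{Dw} and Lemma \ref{lemZ}, this proves both estimates for the first and third terms of \eqref{four}.

We next use them with $U(\tau)$. The function $f(U(\tau)z)-f(z)$ is $O_K(\tau^{1/4-\eps})$ in $L^2$, and it changes by $O_K(\tau^{1/4-\eps}\|w\|_X)$. Together with \eqref{Dw}, this handles the second term.

For the last term we use that $f$ is $C^3$. We have $|R(z,D_\tau z)f(z)|\lesssim M^{2p-2}|D_\tau z|^2$. When $z$ is replaced by $z+w$, the integrand changes by at most
$$CM^{2p-3}|w||D_\tau z|^2+CM^{2p-2}\big(|D_\tau z|+|D_\tau w|\big)|D_\tau w| .$$
The integrals of these functions satisfy the required bounds.
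\end{proof}

\section{The potential energy of Gaussian free waves}\label{sectgauss}
\subsection{Regularity in time}
To treat the endpoint $p=7/2$ we need the next estimate without any loss.

\begin{lemma}\label{lemholder}
We have $\|P(U(\tau)\varphi)-P(\varphi)\|_{L^2(\mu)}\lesssim\tau^{3/4}$ for $0<\tau\le1$.
\end{lemma}
\begin{proof}
It is enough to give a uniform bound for $F=P(\varphi)$ when the series \eqref{series} is truncated. We expand $F$ in the complex Hermite polynomials of the $\gamma_n$. Composition with $U(\tau)$ multiplies the polynomial of degrees $(k_n,l_n)$ in $(\gamma_n,\bar\gamma_n)$ by $\exp(-i\tau\sum\lambda_n(k_n-l_n))$. This number differs from $1$ by at most $\sum\theta_n(k_n+l_n)$, where $\theta_n=\min(2,\tau\lambda_n)$. Expanding the square, and writing $\nabla_n=(\partial_{\gamma_n},\partial_{\bar\gamma_n})$, we obtain
\begin{equation}\label{chaos}
\E|F\circ U(\tau)-F|^2\le\sum_n\theta_n^2\,\E|\nabla_nF|^2+\sum_{n,m}\theta_n\theta_m\,\E|\nabla_n\nabla_mF|^2 .
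\end{equation}

We have $\partial_{\bar\gamma_n}F=\lambda_n^{-1/2}\langle f(\varphi),e_n\rangle$. From \eqref{variance},
$$\E\|f(\varphi)-f(\Pi_{\le N}\varphi)\|_2^2\lesssim N^{-1},\qquad\E\|f(\Pi_{\le N}\varphi)\|_{\HH^1}^2\lesssim N .$$
Thus $\E\|\Pi_Nf(\varphi)\|_2^2\lesssim N^{-1}$. The first sum in \eqref{chaos} is then bounded by $C\sum_N\min(1,\tau N^2)^2N^{-3}\lesssim\tau^{3/2}$.

The second derivatives of $F$ are $(\lambda_n\lambda_m)^{-1/2}\int b\,e_ne_m$, where $b$ is $V(\varphi)$, $W(\varphi)$ or $\overline{W(\varphi)}$. We use $\theta_m/\lambda_m\le\tau$, Parseval's identity and \eqref{spectral}. The second sum is bounded by a sum of terms
$$\tau\,\E\int|b|^2\sum_n\frac{\theta_n}{\lambda_n}e_n^2\lesssim\tau\sum_NN\min(\tau,N^{-2})\lesssim\tau^{3/2}.\qedhere$$
\end{proof}

For $0<\delta<t_K$ we set
$$j_\delta(\varphi):=\Theta_{\delta,t_K}\big[P(U(\cdot)\varphi)\big],\qquad\varrho(\delta):=\int_\delta^1t^{\frac12-2a}dt .$$
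Note that $\varrho(\delta)$ stays bounded as $\delta\to0$ if and only if $a<3/4$.

\begin{lemma}\label{lemj}
We have $\|j_\delta\|_{L^2(\mu)}^2\lesssim\varrho(\delta)$.
\end{lemma}
\begin{proof}
Composition with $U(t)$ is a $2\pi$-periodic unitary group on $L^2(\mu)$. So we have an orthogonal expansion $P\circ U(t)=\sum_{k\in\Z}e^{ikt}P_k$. Lemma \ref{lemholder} with $\tau=1/M$ gives $\sum_{M\le|k|<2M}\|P_k\|_{L^2(\mu)}^2\lesssim M^{-3/2}$. Splitting the integral at $t=1/|k|$ and using the monotonicity of $g$, we get
$$\big|\Theta_{\delta,t_K}[e^{ik\cdot}]\big|=\Big|k\int_\delta^{t_K}g(t)e^{ikt}dt\Big|\lesssim\min(|k|,\delta^{-1})^a .$$
Hence $\|j_\delta\|_{L^2(\mu)}^2\lesssim\sum_M\min(M,\delta^{-1})^{2a}M^{-3/2}\lesssim\varrho(\delta)$, the sum being over dyadic $M$.
\end{proof}

\subsection{A law of large numbers}
We set $\mathcal W(\varphi)=\pi^{-1/2}\|W(\varphi)\|_2^2$. This is almost surely positive and finite.

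\begin{prop}\label{propLLN}
For $0<\tau\le\pi/8$ we have
$$\big\|\B_\tau(\varphi)-\sqrt\tau\,\mathcal W(\varphi)\big\|_{L^1(\mu)}\lesssim\tau^{\frac35-\eps}.$$
\end{prop}
\begin{proof}
Let $N=\tau^{-2/5}$, so that $\tau N=N^{-3/2}=\tau^{3/5}$. We write $U=U(\tau)$ and split $\varphi$ into the independent parts $\ell=\Pi_{\le N}\varphi$ and $h=\Pi_{>N}\varphi$. The notation $Y\prec c$ means that $\|Y\|_{L^m(\mu)}\lesssim cN^\eps$ for all $m<\infty$ and $\eps>0$. We call $Y$ negligible if $Y\prec N^{-3/2}$.

By \eqref{variance} and \eqref{gausssup}, we have $\|\ell\|_q+\|h\|_q\prec1$ for $2<q\le\infty$, and
$$\|h\|_\infty\prec N^{-\frac12},\quad\|\ell'\|_\infty+\|x\ell\|_\infty\prec N^{\frac12},\quad\|\ell''\|_\infty+\|\ell'\|_4^2\prec N^{\frac32},\quad\|D_\tau\ell\|_\infty\prec N^{-1}.$$
The same holds for $U\ell$ and $Uh$. Let $\Lambda=\Pi_{>N}H^{-1/2}$ be the square root of the covariance of $h$. Its operator norm is at most $N^{-1}$, and \eqref{variance} gives the Hilbert--Schmidt bound
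\begin{equation}\label{HS}
\|b\Lambda\|_{HS}\lesssim N^{-\frac12}\|b\|_2 .
\end{equation}
Consequently, if $A$ is bounded on $L^2$ and each $h^\sharp$ stands for $h$ or $\bar h$, then
\begin{equation}\label{fluct}
\operatorname{Var}\langle A(bh^\sharp),h^\sharp\rangle\lesssim\|\Lambda Ab\Lambda\|_{HS}^2\lesssim N^{-3}\|A\|^2\|b\|_2^2 .
\end{equation}
Higher moments of these centered quadratic forms are controlled by their variance.

We expand $f(\varphi)=f_0+f_1+f_2$ with $f_0=f(\ell)$, $f_1=f'(\ell)h$ and $f_2=R(\ell,h)$. In the same way $f(U\varphi)=\tilde f_0+\tilde f_1+\tilde f_2$. Since $2(p-2)>2$, we have $\|f_j\|_2+\|\tilde f_j\|_2\prec N^{-j/2}$. Also
$$\|f_0\|_{\HH^1}+\|\tilde f_0\|_{\HH^1}\prec N^{\frac12},\qquad\|D_\tau f_0\|_2\prec N^{-\frac34},\qquad\|\tilde f_0-f_0\|_2\prec N^{-1}.$$
Then $\B_\tau(\varphi)$ is the sum of the terms $I_{jk}=\im\langle\tilde f_j,Uf_k\rangle$. Those with $j+k\ge3$ are negligible.

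\smallskip
\emph{The term $I_{00}=\B_\tau(\ell)$.} In \eqref{four}, the first term is $\prec\tau N$, the second is $\prec N^{-7/4}$ and the fourth is $\prec N^{-2}$. For the third we write
$$\langle D_\tau\ell,G(\ell)\rangle=-i\int_0^\tau\Big(\langle\partial_xU(s)\ell,\partial_xG(\ell)\rangle+\langle xU(s)\ell,xG(\ell)\rangle\Big)ds .$$
This is $\prec\tau N$ by the duality between $L^\infty$ and $L^1$. So $I_{00}$ is negligible.

\smallskip
\emph{The terms $I_{10}$ and $I_{01}$.} They are sums of expressions $\im\langle h^\sharp,\Gamma\rangle$, where $\Gamma$ depends only on $\ell$. Up to a factor $U^{\pm1}$, $\Gamma$ is the product of $Uf_0$ or $U^{-1}\tilde f_0$ with a function $b$ such that $\|b\|_\infty\prec1$ and $\|b'\|_\infty\prec N^{1/2}$. Hence $\|\Gamma\|_{\HH^1}\prec N^{1/2}$. Given $\ell$, these terms are centered Gaussians with standard deviation at most $\|\Lambda\Gamma\|_2\le N^{-2}\|\Gamma\|_{\HH^1}$. They are negligible.

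\smallskip
\emph{The terms $I_{20}$ and $I_{02}$.} Their sum is $\im\langle\tilde f_2-f_2,f_0\rangle$, up to an error $\prec N^{-7/4}$. Let $q(h)=\frac12\im\langle f''(\ell)[h,h],f_0\rangle$. We use Taylor's formula and $\|f_0\|_1\prec1$. Up to a negligible error, the sum is $q(Uh)-q(h)$. Its mean given $\ell$ is zero, because $Uh$ and $h$ have the same law. It is therefore negligible by \eqref{fluct}.

\smallskip
\emph{The term $I_{11}$.} We may replace $f'(U\ell)$ by $f'(\ell)$, with an error $\prec N^{-2}$. Write $V=V(\ell)$ and $W=W(\ell)$, and let $\E_h$ be the expectation given $\ell$. By \eqref{fluct}, $I_{11}$ is then equal, up to a negligible error, to
\begin{equation}\label{I11}
\im\E_h\langle VUh,U(Vh)\rangle+\im\E_h\langle W\overline{Uh},U(W\bar h)\rangle .
\end{equation}
The mixed terms have mean zero, by the invariance of $h$ under constant phases.

We now commute $U$ with $b\in\{V,W\}$. We have $\|b\|_2\prec1$, $\|b'\|_2\prec N^{1/2}$ and $\|b''\|_2\prec N^{3/2}$. As in \eqref{HS}, $\|[U,b]\Lambda\Pi_{>N^2}\|_{HS}\prec N^{-1}$. On the remaining modes we use
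$$[U,b]=i\int_0^\tau U(\tau-s)\,(b''+2b'\partial_x)\,U(s)\,ds .$$
With \eqref{variance} this gives
$$\|[U,b]\Lambda\Pi_{\le N^2}\|_{HS}\lesssim\tau\big(N^{-\frac12}\|b''\|_2+N\|b'\|_2\big)\prec N^{-1}.$$
By \eqref{HS} and the Cauchy--Schwarz inequality, we can thus replace $U(bh^\sharp)$ by $bUh^\sharp$ in \eqref{I11}, with a negligible error. The first term then vanishes. Since $\overline{Uh}=U^{-1}\bar h$, the second one becomes
\begin{equation}\label{main}
\int|W(\ell)|^2\sum_{\lambda_n>N^2}\frac{\sin(2\tau\lambda_n)}{\lambda_n}\,e_n(x)^2\,dx .
\end{equation}

Adding the modes $\lambda_n\le N^2$ changes the sum by $O(\tau N)$, by \eqref{spectral}. To compute the full sum we use \eqref{mehler} at the complex time $r+is$ and let $r\to0$. The kernel is dominated by $(\sin2s)^{-1/2}$, and we find
$$\sum_n\frac{\sin(2\tau\lambda_n)}{\lambda_n}e_n(x)^2=\int_0^{2\tau}\frac{\cos(\frac\pi4+x^2\tan s)}{\sqrt{2\pi\sin2s}}\,ds=\sqrt{\frac\tau\pi}+O\big(\tau^{\frac34}\langle x\rangle^{\frac12}\big).$$
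By \eqref{variance} we have $\int|W(\ell)|^2\langle x\rangle^{1/2}\prec1$. Moreover $\mathcal W(\ell)-\mathcal W(\varphi)\prec N^{-1/2}$. So \eqref{main} equals $\sqrt\tau\,\mathcal W(\varphi)$ up to a negligible error.
\end{proof}

\section{Proof of Theorem \ref{thwave}}\label{sectpf1}
Existence and uniqueness were obtained in Section \ref{sectwave}. The sets $\{Z\le K\}$, with $K$ an integer, cover a set of full measure.

\subsection{Absolute continuity for $p>7/2$}
Let $u$ be given by Proposition \ref{proplocal}, with $\delta>0$. By Lemma \ref{lemB}, the last term of \eqref{expansion} is $O_K(t^{3/2-a-\eps})$. We have $|g'(t)|\lesssim t^{-a-1}$, and $\frac32-2a-\eps>0$ since $a<3/4$. Therefore
\begin{equation}\label{key}
\big|\Theta_{\delta,t_K}[P(u)]-j_\delta(\varphi+\omega)\big|\le C_K,
\end{equation}
uniformly in $\delta$.

We take $\beta=1$, $\omega=0$ and call this solution $u^\delta$. The datum $u^\delta(\delta)=U(\delta)\varphi$ has law $\mu$. We apply \eqref{density} to the indicator function of an open set $O\subset\HH^{-1}$. With \eqref{key}, it gives for every $R>0$
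$$\mu\big(Z\le K,\ j_\delta\le R,\ u^\delta(t_K)\in O\big)\le C_Ke^R\mu(O).$$
By Lemma \ref{lemj}, $\mu(j_\delta>R)\le CR^{-2}$ uniformly in $\delta$. We have $u^\delta(t_K)\to u_\varphi(t_K)$ as $\delta\to0$, so Fatou's lemma yields
$$\mu\big(Z\le K,\ u_\varphi(t_K)\in O\big)\le C_Ke^R\mu(O)+CR^{-2}.$$
By outer regularity, the law of $u_\varphi(t_K)$ on $\{Z\le K\}$ is absolutely continuous with respect to $\mu$. By Proposition \ref{propqi}, the flow from $t_K$ to $t_*$ preserves this property. Letting $K\to\infty$ we get $\Omega_*\mu\ll\mu$.

\subsection{Singularity for $p\le7/2$}
Now $a\ge3/4$, so $\varrho(\delta)\to\infty$. Set
$$I(t):=\int_0^tg(s)\sqrt{t-s}\,ds,\qquad\text{so that}\quad I'(t)\simeq t^{\frac12-a}.$$
On $\{Z\le K\}$ and for $t\le t_K$, we define $e(t)$ by
\begin{equation}\label{second}
P(u_\varphi(t))=P(U(t)\varphi)-2\,\mathcal W(\varphi)I(t)+e(t).
\end{equation}
To estimate $e(t)$ we make three replacements in \eqref{expansion}, with $\tau=t-s$.
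\begin{itemize}
\item We replace $\B_\tau(u_\varphi(s))$ by $\B_\tau(U(s)\varphi)$. The error is $O_K(\tau^{1/2-\eps}s^{1-a-\eps})$, by Lemma \ref{lemB} and \eqref{wbound}.
\item We replace $\B_\tau(U(s)\varphi)$ by $\sqrt\tau\,\mathcal W(U(s)\varphi)$. The error is $O(\tau^{3/5-\eps})$ in $L^1(\mu)$, by Proposition \ref{propLLN}.
\item We replace $\mathcal W(U(s)\varphi)$ by $\mathcal W(\varphi)$. These differ by $O_K(s^{\sigma/2})$, by Lemma \ref{lemZ}.
\end{itemize}
Since $a<1$, there is $\kappa>0$ such that $\E\big[1_{\{Z\le K\}}|e(t)|\big]\lesssim_Kt^{3/2-a+\kappa}$. Hence
$$\E\Big[1_{\{Z\le K\}}\big|\Theta_{\delta,t_K}[e]\big|\Big]\lesssim_K1+\delta^{\frac32-2a+\kappa}+\int_\delta^1t^{\frac12-2a+\kappa}dt=o(\varrho(\delta)).$$
Applying $\Theta_{\delta,t_K}$ to \eqref{second} we obtain
$$\Theta_{\delta,t_K}[P(u_\varphi)]=j_\delta(\varphi)+2\,\mathcal W(\varphi)\int_\delta^{t_K}gI'\,dt+\Theta_{\delta,t_K}[e].$$
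The integral is comparable to $\varrho(\delta)$ as $\delta\to0$, while $\|j_\delta\|_{L^2(\mu)}\lesssim\sqrt{\varrho(\delta)}$. Since $\mathcal W>0$ almost surely, the left side tends to $+\infty$ in probability on $\{Z\le K\}$. A diagonal extraction gives a sequence $\delta_k\to0$ and a Borel set $\mathcal G\subset\{Z<\infty\}$ of full measure such that
\begin{equation}\label{diverge}
\lim_{k\to\infty}\Theta_{\delta_k,t_K}[P(u_\varphi)]=+\infty\qquad\text{for }\varphi\in\mathcal G\text{ and all integers }K\ge \max(1,Z(\varphi)).
\end{equation}

Consider now the solutions with $u(t_*)=\psi$. Taking $h=1$ in \eqref{density} gives
$$\int e^{\Theta_{\delta_k,t_*}[P(u)]}\,d\mu(\psi)=1 .$$
By Fatou's lemma there is a Borel set $\Sigma$ of full measure on which $P(\psi)<\infty$, \eqref{apriori} holds, and $\liminf_k\Theta_{\delta_k,t_*}[P(u)]<\infty$. If $\psi=\Omega\varphi\in\Sigma$, then $u=u_\varphi$, and $\Theta_{t_K,t_*}[P(u)]$ is finite and independent of $k$. Comparing with \eqref{diverge}, we conclude that
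\begin{equation}\label{disjoint}
\Omega(\mathcal G)\cap\Sigma=\emptyset .
\end{equation}
Thus $\mu(\Sigma)=1$ and $\Omega_*\mu(\Sigma)=0$. This ends the proof of Theorem \ref{thwave}.

\section{Proof of Theorem \ref{thscat}}\label{sectpf2}
In this section $u$ is the solution with $u(t_*)=\psi$, and we assume that \eqref{apriori} holds.

\begin{lemma}\label{lemunique}
Suppose that $Z(S\psi)<\infty$, and that either $\psi\in\mathcal R$ or $p>p_0$. Then $\psi=\Omega S\psi$.
\end{lemma}
\begin{proof}
Let $\varphi=S\psi$ and $w=u-u_\varphi$. Then $w(t)\to0$ in $\HH^{-1}$ as $t\to0$. Since $e^{-rH}$ is a contraction on $L^{p+1}$,
$$\frac d{dt}\langle w,e^{-rH}w\rangle=2g\im\langle f(u)-f(u_\varphi),e^{-rH}w\rangle\lesssim g\,\big(P(u)+P(u_\varphi)\big).$$
The right side is integrable near $0$. Integrating and letting $r\to0$, we find that $w(t)\in L^2$ and that $\|w(t)\|_2\to0$ as $t\to0$. Next,
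$$\frac d{dt}\|w\|_2^2=2g\int\big(|u|^{p-1}-|u_\varphi|^{p-1}\big)\im(u_\varphi\bar w)\lesssim g\,\|u_\varphi\|_\infty\big(\|u\|_\infty+\|u_\varphi\|_\infty\big)^{p-2}\|w\|_2^2 .$$
The coefficient of $\|w\|_2^2$ is integrable if $\psi\in\mathcal R$. Recall that $u_\varphi\in L^QL^\infty$ near $t=0$. So by \eqref{apriori} the coefficient is also integrable if $a(1+\frac{p-2}{p+3})<1$. This condition reads $2p^2-7p+1>0$, that is $p>p_0$. Gronwall's lemma gives $w=0$.
\end{proof}

\subsection*{Proof of (3)}
Under either assumption of Lemma \ref{lemunique}, $S\psi\in\mathcal G$ implies $\psi\in\Omega(\mathcal G)$. By \eqref{disjoint}, this happens only on a null set. Since $\mu(\mathcal G)=1$, both assertions follow.

\subsection*{Proof of (1)}
The map $\Omega$ takes its values in $\mathcal R$, and $S\Omega\varphi=\varphi$. As $\Omega_*\mu\ll\mu$, we get $\mu\ll S_*(1_{\mathcal R}\mu)$.

For the converse we cannot use Lemma \ref{lemj}, since $S\psi$ is not yet known to be a typical Gaussian sample. We shall use instead an exponential moment of $j_\delta$, which we obtain by doubling the coupling constant. Let
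$$\mathcal K:=\{\varphi+\omega:\ Z(\varphi)+\|\omega\|_X\le K\},$$
which is a compact subset of $\HH^{-1}$. We apply \eqref{density} with $\beta=2$, $r=\delta$, $t=t_K$ and $h=1$. Together with \eqref{key}, it gives
\begin{equation}\label{expmoment}
\sup_{0<\delta<t_K}\int_{\mathcal K}e^{-2j_\delta}\,d\mu\le C_K .
\end{equation}

We return to $\beta=1$. Let $\mu_K$ be the law of $u(t_*)$ when $u(t_K)$ has law $\mu$. It is equivalent to $\mu$. Set $S_\delta\psi=U(-\delta)u(\delta)$. By \eqref{density}, \eqref{key} and \eqref{expmoment}, every open set $O$ satisfies
\begin{equation}\label{half}
\mu_K\big(S_\delta\psi\in O\cap\mathcal K\big)\le C_K\int_{O\cap\mathcal K}e^{-j_\delta}d\mu\le C_K\,\mu(O)^{\frac12}.
\end{equation}
Let $E_K$ be the set of $\psi$ such that $S_\delta\psi\in\mathcal K$ for all $\delta$. Letting $\delta\to0$ in \eqref{half}, we get $\mu_K(E_K\cap S^{-1}O)\le C_K\mu(O)^{1/2}$. Hence $S_*(1_{E_K}\mu)\ll\mu$.

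It remains to check that almost every $\psi\in\mathcal R$ belongs to some $E_K$. We may assume $Z(\psi)<\infty$. Write $S_t\psi=U(-t_*)\psi+\omega(t)$, where
$$\omega(t)=i\int_t^{t_*}g(s)U(-s)f(u(s))\,ds .$$
The function $g(1+\|u\|_\infty)^{p-1}$ is integrable on $(0,t_*)$. The first line of \eqref{product} and Gronwall's lemma show that $\|\omega(t)\|_2$ is bounded. The second line, used with $\zeta(s)$, then gives
$$\|(\T_\zeta-1)\omega(t)\|_2\lesssim_\psi\int_t^{t_*}g\,(1+\|u\|_\infty)^{p-1}\big(\|(\T_\zeta-1)\omega(s)\|_2+|\zeta|^\sigma\big)ds .$$
By Gronwall's lemma again, $\sup_t\|\omega(t)\|_X<\infty$. So $\psi\in E_K$ for large $K$.

\subsection*{Proof of (2)}
By \eqref{apriori}, $\mu(\mathcal R)=1$ as soon as $a(1+\frac{p-1}{p+3})<1$. This condition reads $p^2-3p-2>0$, that is $p>p_1$. Since $p_1>7/2$, part (1) shows that $S_*\mu$ is equivalent to $\mu$. In particular $Z(S\psi)<\infty$ almost surely, and Lemma \ref{lemunique} gives $\Omega S\psi=\psi$ almost surely. Hence $\Omega_*\mu$ is equivalent to $\Omega_*S_*\mu=\mu$. By complex conjugation $(S_+)_*\mu$ is equivalent to $\mu$, and therefore so is $(S_+\circ\Omega)_*\mu$. This ends the proof of Theorem \ref{thscat}.

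\end{document}
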